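\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\rd{\mathbb{R}^d}
\def\eps{\varepsilon}
\def\px{\langle x\rangle}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cI{\mathcal{I}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
We prove that the eigenfunctions of the $N$-electron Coulomb Hamiltonian extend holomorphically to the sector in which every interparticle vector has imaginary part shorter than its real part, and that bound states decay exponentially in a narrower sector. We deduce that a bound state can be approximated in the energy norm by $D$ explicitly correlated Gaussians with error $O(\exp(-cD^{1/(4N)}))$. For $N\geq2$ the earlier bounds were algebraic in $D$. In particular, each energy level of a fixed atom or molecule can be computed to $b$ digits in time polynomial in $b$.
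\end{abstract}

\title[Many-electron wave functions]{Holomorphic extension and Gaussian approximation of many-electron wave functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This paper deals with the holomorphic extension of electronic wave functions and with its consequences for their approximation. For $N$ electrons and $K\geq1$ nuclei of charges $Z_a>0$, fixed at distinct points $R_a\in\R^3$, the equation reads, in suitable units,
\begin{equation}\label{eq}
H\psi=E\psi,\qquad H=-\Delta+V,
\end{equation}
\[
V(x)=\sum_{i<j}\frac1{|x_i-x_j|}-\sum_{i,a}\frac{Z_a}{|x_i-R_a|},
\]
where $x=(x_1,\ldots,x_N)\in\rd$ and $d=3N$. Many of the most accurate computations for small atoms and molecules expand $\psi$ in the \emph{explicitly correlated Gaussians} of Boys \cite{Boys} and Singer \cite{Singer},
\begin{equation}\label{ecg}
\exp\Big(-\sum_{i,j=1}^N a_{ij}(x_i-\xi_i)\cdot(x_j-\xi_j)\Big),
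\end{equation}
where $\xi\in\rd$ and $(a_{ij})$ is real, symmetric and positive definite; see the review \cite{Mitroy}. The basic question about this method is whether its error decays exponentially in a power of the number $D$ of terms.

For one electron the question is well understood. Kutzelnigg \cite{Kutz} and Braess \cite{Braess} obtained the rate $e^{-c\sqrt D}$ for hydrogen; see also Bachmayr, Chen and Schneider \cite{BCS} and the recent numerical study \cite{Wang}. Exponential rates for $hp$ finite elements and potentials with point singularities were proved by Maday and Marcati \cite{MM}. For $N\geq2$, expansions in products of orbitals are in general limited to algebraic rates by the electron-electron cusps; see Hill \cite{Hill}, Sobolev \cite{Sob} and Fournais and Sobolev \cite{FSob}. The strongest result we know for correlated Gaussians is due to Scholz and Yserentant \cite{SY}, who showed that algebraic rates of arbitrary order can be reached. To our knowledge no exponential rate has been proved for a system of interacting electrons, not even for helium.

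The obstacle is the regularity theory. Eigenfunctions are locally Lipschitz by Kato \cite{Kato}, and their analytic structure at a collision of two particles was determined in \cite{FHHS2}. Fournais and S{\o}rensen \cite{FS} and Ammann, Mougel and Nistor \cite{AMN} bound derivatives of each order by powers of the distance to the collision set, and Hearnshaw and Sobolev \cite{HS} give better bounds for derivatives that move a whole cluster of electrons. Factorial bounds for such cluster derivatives, at a fixed distance from the other particles, underlie the analyticity of the electron density \cite{FHHS1,Jecko}. An exponential rate requires factorial bounds that hold uniformly over all relative sizes of all clusters, and up to infinity.

Our model for such bounds is the work of Cappiello and Nicola \cite{CN}. They showed that decaying solutions of globally elliptic equations with analytic symbols extend to a sector $|y|\leq\eps(1+|x|)$, and decay exponentially there. Their method is to sum, with factorial weights, the norms of derivatives multiplied by powers of $x$, and to bound each partial sum in terms of the previous one. We adapt this idea to a sector with one condition for each pair of particles.

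Let $\cI$ be the set of the electron-electron pairs $(i,j)$, $i<j$, and of the electron-nucleus pairs $(i,a)$. For $\nu\in\cI$ set, respectively,
\[
r_\nu(x)=x_i-x_j,\quad \ell_\nu y=y_i-y_j,\qquad\text{or}\qquad r_\nu(x)=x_i-R_a,\quad \ell_\nu y=y_i.
\]
Thus $V=\sum_\nu q_\nu|r_\nu|^{-1}$ with real constants $q_\nu$. Let $\Sigma\subset\rd$ be the set where some $r_\nu$ vanishes. For $x\notin\Sigma$ we define a norm on $\rd$ and a sector of $\C^d$ by
\begin{equation}\label{sector}
|y|_x=\max_{\nu\in\cI}\frac{|\ell_\nu y|}{|r_\nu(x)|},\qquad
\cC_\eps=\{x+iy:\ x\notin\Sigma,\ |y|_x<\eps\}.
\end{equation}
The main result is the following.

\begin{theorem}\label{main}
Let $\psi\in H^1(\rd)$ solve \eqref{eq}. Then $\psi$ extends to a holomorphic function in $\cC_1$. If moreover
\begin{equation}\label{decay}
e^{a_0|x|}\psi\in L^2(\rd)\quad\text{for some }a_0>0,
\end{equation}
then there exist $\eps,c,C>0$ such that
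\begin{equation}\label{bound}
|\psi(x+iy)|\leq Ce^{-c|x|},\qquad x+iy\in\cC_\eps.
\end{equation}
\end{theorem}

The aperture $1$ is optimal for every nonzero eigenfunction; see Subsection \ref{sharp}. The anisotropy of the sector is essential for us. Two electrons at a small distance $\delta$ from each other, and at distance $1$ from all other particles, can be moved together by an imaginary amount of order $1$, whereas isotropic estimates allow only a motion of order $\delta$.

The Pauli principle enters as follows. Fix a group $\Gamma$ of permutations of the electrons, for instance those that preserve a given assignment of spins, and let $\cS$ be the orthogonal projection onto the functions antisymmetric under $\Gamma$. Let $E_1\leq E_2\leq\cdots$ be the eigenvalues of $H$ on $\cS L^2(\rd)$ that lie below the essential spectrum of this restriction. The corresponding eigenfunctions satisfy \eqref{decay}; see \cite{CT} and \cite[Chapter 5]{Ys}. Hence the next theorem answers the above question for all of them.

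\begin{theorem}\label{gauss}
Let $\psi\in H^1(\rd)$ satisfy \eqref{eq} and \eqref{decay}. There exist $c,C>0$ such that, for every $D\geq1$, some linear combination $\psi_D$ of at most $D$ functions \eqref{ecg} satisfies
\[
\|\psi-\psi_D\|_{H^1}\leq C\exp(-cD^{\gamma}),\qquad \gamma=\frac1{4N}.
\]
If $K=1$, $R_1=0$ and $\psi$ is invariant under the simultaneous action of $O(3)$ on the electrons, the same holds with all centres $\xi=0$ and $\gamma=2/(N(N+3))$.
\end{theorem}

The last exponent is $1/2$ for hydrogen, in agreement with \cite{Kutz,Braess}, and $1/5$ for helium. If polynomial prefactors are allowed, the Gaussians can be chosen in advance, with exponents in geometric progression. For $m\in\Z^{\cI}$ put
\begin{equation}\label{Qm}
Q_m(x)=\sum_{\nu\in\cI}4^{-m_\nu}|r_\nu(x)|^2.
\end{equation}

\begin{theorem}\label{energy}
There are spaces $\cV_n$, depending only on $N$ and the points $R_a$ and spanned by $O(n^{4N})$ functions $x^\alpha e^{-Q_m}$, with the following property. For each eigenvalue $E_j$ as above, the $j$th Rayleigh--Ritz value $E_j^{(n)}$ of $H$ on $\cS\cV_n$ satisfies
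\[
0\leq E_j^{(n)}-E_j\leq Ce^{-cn}\qquad\text{for large }n.
\]
If the $Z_a$ and the coordinates of the $R_a$ are rational, there is an algorithm which, given $b$, returns $E_j$ with error at most $2^{-b}$ in a number of bit operations polynomial in $b$.
\end{theorem}

The constants and the algorithm depend on the molecule and on the state, and nothing is claimed about polynomial dependence on $N$. The exponent $1/(4N)$ is the best that a linear method can achieve on the functions satisfying \eqref{bound} (Subsection \ref{sharp}). We do not know the optimal exponent for an individual eigenfunction.

To prove Theorem \ref{main} we replace the dilations and translations behind \cite{CN} by the distortions $x_i\mapsto x_i+\lambda v(x_i)$. These were introduced by Hunziker \cite{Hun}, extending the complex scaling of Balslev and Combes \cite{BC}, and were used by Jecko \cite{Jecko}. The new point is to obtain pointwise bounds that are uniform over all Lipschitz fields $v$, and then to adapt $v$ to a given configuration by Kirszbraun's theorem. The passage from weighted analytic bounds to exponential rates through a geometric decomposition follows the principle of $hp$ approximation; cf.\ \cite{BG,CDN}.

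In Section \ref{prelim} we collect some facts on Lipschitz fields, dyadic scales and weighted Sobolev spaces. In Section \ref{space} we describe the functions satisfying \eqref{bound} by their derivatives and approximate them by Gaussians. Theorem \ref{main} is proved in Section \ref{proof}. Section \ref{appl} contains the proofs of Theorems \ref{gauss} and \ref{energy} and the sharpness statements.

\section{Notation and preliminary results}\label{prelim}
We write $\px=(1+|x|^2)^{1/2}$, and $z\cdot w=\sum z_jw_j$ also for complex vectors. Square roots are principal. The constants $c,C$ may change from line to line. From \eqref{sector} we have
\begin{equation}\label{norms}
|y|\leq C\px|y|_x,\qquad |y|_x\leq 2|y|\sum_\nu|r_\nu(x)|^{-1}.
\end{equation}

\subsection{Lipschitz fields}
Let $\cL$ be the set of the maps $v:\R^3\to\R^3$ that have Lipschitz constant at most $1$ and vanish at all the $R_a$. For $v\in\cL$ set $X(x)=(v(x_1),\ldots,v(x_N))$. Then, uniformly in $v$,
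\begin{equation}\label{X}
\|DX\|_{L^\infty}\leq1,\qquad |\ell_\nu X(x)|\leq|r_\nu(x)|,\qquad |X(x)|\leq C\px.
\end{equation}
Kirszbraun's theorem \cite{Kir} states that a Lipschitz map from a subset of $\R^3$ to $\R^3$ extends to $\R^3$ with the same Lipschitz constant. It gives a converse to \eqref{X}.

\begin{lemma}\label{kirs}
Let $x\notin\Sigma$ and $y\in\rd$, $|y|_x\leq1$. There exists $v\in\cL$ with $X(x)=y$. If $|y|_x<1$, we can take $v\in C_0^\infty$, with Lipschitz constant less than $1$, and with $X=y$ in a neighbourhood of $x$.
\end{lemma}
\begin{proof}
The condition $|y|_x\leq1$ says exactly that the map $x_i\mapsto y_i$, $R_a\mapsto0$ has Lipschitz constant at most $1$, so it extends to some $v\in\cL$. If $|y|_x<1$, consider the map equal to $y_i$ on the ball $B(x_i,2\delta)$, and to $0$ on the balls $B(R_a,2\delta)$ and outside $B(0,1/\delta)$. For small $\delta$ its Lipschitz constant is less than $1$. We extend it and convolve with a nonnegative mollifier supported in $B(0,\delta)$.
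\end{proof}

\subsection{Dyadic scales}
We call $m\in\Z^\cI$ \emph{admissible} if the cell
\[
\Omega_m=\{x\in\rd:\ 2^{m_\nu-1}\leq|r_\nu(x)|\leq2^{m_\nu+1}\text{ for all }\nu\in\cI\}
\]
is not empty.

\begin{lemma}\label{count}
At most $Cn^N$ admissible $m$ satisfy $\max_\nu|m_\nu|\leq n$, for $n\geq1$.
\end{lemma}
\begin{proof}
We add the electrons one at a time. Let $x\in\Omega_m$, and let $P$ be a point nearest to $x_j$ among $R_1,\ldots,R_K,x_1,\ldots,x_{j-1}$. For any other point $P'$ in this list, the triangle inequality shows that $|x_j-P'|$ is within a factor $2$ of $\max\{|x_j-P|,|P-P'|\}$. Now $|P-P'|$ is either a distance between nuclei, or is determined within a factor $2$ by the entries of $m$ already chosen. Once we choose $P$ and the entry belonging to the pair $x_j,P$, only boundedly many possibilities remain for the other new entries. Each electron thus contributes a factor $O(n)$.
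\end{proof}

\subsection{Weighted Sobolev spaces}
For $s\in\{-1,0,1\}$, $2\leq p<\infty$ and $0\leq\kappa\leq1$, let $W^{s,p}_\kappa$ be the space with norm $\|e^{\kappa\px}u\|_{W^{s,p}(\rd)}$, and put $L^p_\kappa=W^{0,p}_\kappa$. The operators $\nabla:W^{1,p}_\kappa\to L^p_\kappa$ and $\dv:L^p_\kappa\to W^{-1,p}_\kappa$ are bounded uniformly in $\kappa$, and
\begin{equation}\label{loss}
\|\px u\|_{L^p_\kappa}\leq(\kappa'-\kappa)^{-1}\|u\|_{L^p_{\kappa'}},\qquad\kappa<\kappa'.
\end{equation}
The operator $1-\Delta:W^{1,p}\to W^{-1,p}$ is an isomorphism, and conjugation by $e^{\kappa\px}$ changes it by $O(\kappa)$ in norm. Hence there exists $\kappa_p\in(0,1]$ such that
\begin{equation}\label{res}
\|(1-\Delta)^{-1}u\|_{W^{1,p}_\kappa}\leq C\|u\|_{W^{-1,p}_\kappa},\qquad0\leq\kappa\leq\kappa_p.
\end{equation}
The conjugate exponent $p'$ is less than $3$, so Hardy's inequality in $\R^3$ gives $\||r_\nu|^{-1}\phi\|_{L^{p'}}\leq C\|\nabla\phi\|_{L^{p'}}$. By duality,
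\begin{equation}\label{hardy}
\|hu\|_{W^{-1,p}_\kappa}\leq C\|u\|_{L^p_\kappa}\qquad\text{if }|h|\leq1+\sum_\nu|r_\nu|^{-1}.
\end{equation}

\begin{lemma}\label{boot}
Let $\psi\in H^1(\rd)$ satisfy \eqref{eq} and \eqref{decay}. For every $2\leq p<\infty$ there exists $\kappa>0$ such that $\psi\in W^{1,p}_\kappa$.
\end{lemma}
\begin{proof}
We have $\psi=(1-\Delta)^{-1}(1+E-V)\psi$. By \eqref{res} and \eqref{hardy}, if $\psi\in L^p_\kappa$ with $\kappa\leq\kappa_p$, then $\psi\in W^{1,p}_\kappa$. This space embeds in $L^q_\kappa$ for all finite $q\geq p$ with $1/q\geq1/p-1/d$. Starting from $p=2$ we reach any finite exponent in finitely many steps.
\end{proof}

\section{A space of analytic functions}\label{space}
The following space is the many-body analogue of the space $\cA_{sect}$ of \cite{CN}.

\begin{definition}
A function $f\in C^\infty(\rd\setminus\Sigma)$ belongs to $\cA$ if there exist $A,C,c>0$ such that
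\begin{equation}\label{defA}
|(y\cdot\nabla)^kf(x)|\leq CA^kk!\,|y|_x^k\,e^{-c|x|}
\end{equation}
for all $x\notin\Sigma$, all constant vectors $y\in\rd$ and all $k\geq0$.
\end{definition}

The norm of a symmetric $k$-linear form is at most $k^k/k!\leq e^k$ times its norm on the diagonal. Therefore \eqref{defA} implies
\begin{equation}\label{polar}
|(y^1\cdot\nabla)\cdots(y^k\cdot\nabla)f(x)|\leq C(eA)^kk!\,|y^1|_x\cdots|y^k|_x\,e^{-c|x|}.
\end{equation}
By \eqref{norms}, $\nabla f$ is square integrable on $\rd\setminus\Sigma$. Since $\Sigma$ has codimension $3$, it follows that $\cA\subset H^1(\rd)$.

\begin{proposition}\label{ext}
A function belongs to $\cA$ if and only if, for some $\eps>0$, it extends to a holomorphic function in $\cC_\eps$ satisfying an estimate of the form \eqref{bound}.
\end{proposition}
\begin{proof}
For $f\in\cA$ and $|y|_x<\eps=1/(2eA)$, set
\[
F(x+iy)=\sum_{k\geq0}\frac{i^k}{k!}(y\cdot\nabla)^kf(x).
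\]
The sum is bounded by $2Ce^{-c|x|}$. By \eqref{polar} it can be differentiated term by term, which gives $\partial_{y_j}F=i\partial_{x_j}F$. Thus $F$ is holomorphic.

Conversely, let $|y|_x=1$, $\lambda\in\C$, $|\lambda|\leq\delta$, and $x'=x+(\re\lambda)y$. Then $|r_\nu(x')|\geq(1-\delta)|r_\nu(x)|$, and $|x'|\geq|x|-C\delta\px$ by \eqref{norms}. For small $\delta$, independent of $x$ and $y$, the disc $\{x+\lambda y\}$ therefore lies in $\cC_\eps$, and $|x'|\geq|x|/2-1$ on it. Cauchy's inequalities give \eqref{defA}.
\end{proof}

We now turn to approximation, beginning with a single Gaussian.

\begin{lemma}\label{hermite}
Given $L\geq1$, there exist $\beta\in(0,1/2]$ and $C>0$, depending only on $L$ and $d$, with the following property. Let $1\leq k\leq s\leq\beta n$ be integers. Let $f\in C^\infty(\rd)$ be supported in $|z|\leq L$, with $|\partial^\gamma f|\leq s^{|\gamma|}$ for $|\gamma|\leq k$. Then the $L^2$-orthogonal projection $g$ of $f$ onto $\{Pe^{-s|z|^2}:\deg P\leq n\}$ satisfies
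\[
\|f-g\|_{H^1}\leq Cn2^{-k}.
\]
\end{lemma}
\begin{proof}
Let $a_j=\partial_j+2sz_j$. The operator $\sum a_j^*a_j=-\Delta+4s^2|z|^2-2sd$ has eigenvalues $4sl$, $l=0,1,\ldots$. Write $f=\sum f_l$ for the corresponding Hermite decomposition, so that $g=\sum_{l\leq n}f_l$. Each $a_j$ lowers $l$ by one, whence
\begin{equation}\label{ladder}
\sum_{j_1,\ldots,j_k}\|a_{j_1}\cdots a_{j_k}f\|_{L^2}^2=(4s)^k\sum_ll(l-1)\cdots(l-k+1)\|f_l\|_{L^2}^2.
\end{equation}
Cauchy's inequalities on the polydisc of radius $k/s\leq1$ give
\[
|e^{-s|z|^2}\partial^\gamma e^{s|z|^2}|\leq\gamma!\,(s/k)^{|\gamma|}e^{(2L\sqrt d+d)k}\leq s^{|\gamma|}e^{(2L\sqrt d+d)k}
\]
for $|z|\leq L$ and $|\gamma|\leq k$. Since $a^\alpha f=e^{-s|z|^2}\partial^\alpha(e^{s|z|^2}f)$, Leibniz' formula bounds the left-hand side of \eqref{ladder} by $(C_1s^2)^k$, where $C_1\geq1$ depends only on $L$ and $d$. Take $\beta=1/(2C_1)$. For $l>n\geq2k$ the product in \eqref{ladder} is at least $(l/2)^k\geq(l/n)(n/2)^k$. Hence
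\[
\sum_{l>n}l\|f_l\|_{L^2}^2\leq n\Big(\frac{C_1s}{2n}\Big)^k\leq n4^{-k}.
\]
Finally, $\|f-g\|_{H^1}^2\leq\sum_{l>n}(1+4sl+2sd)\|f_l\|_{L^2}^2\leq Cn^24^{-k}$.
\end{proof}

Fix $L=2(\#\cI)^{1/2}$ and the corresponding $\beta$. For $n\geq1/\beta$ let $s=4^\sigma$ be the largest power of $4$ not exceeding $\beta n$, and set
\[
\cM_n=\{(m_\nu-\sigma)_{\nu\in\cI}:\ m\text{ admissible},\ \max_\nu|m_\nu|\leq n/2\},
\]
\[
\cV_n={\rm span}\{x^\alpha e^{-Q_m}:\ |\alpha|\leq n,\ m\in\cM_n\}.
\]
Then $\cM_n\subset[-n,n]^\cI$. By Lemma \ref{count}, $\#\cM_n\leq Cn^N$, and so $\dim\cV_n\leq Cn^{4N}$.

\begin{theorem}\label{approx}
Let $f\in\cA$. For all large $n$ there exists
\[
f_n=\sum_{m\in\cM_n}P_me^{-Q_m}\in\cV_n\quad\text{with}\quad\|f-f_n\|_{H^1}\leq Ce^{-cn}.
\]
The coefficients of the polynomials $P_m$ are bounded by $2^{Cn^2}$, and are real if $f$ is real. The constants depend on $f$ only through those in \eqref{defA}.
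\end{theorem}
\begin{proof}
We use two integers $k\leq s$ and $\Lambda=\lfloor k/(2d)\rfloor$. The first will be fixed below, comparable to $n$.

Convolving the characteristic function of $B(0,3/2)\subset\R^3$ with $k$ copies of a nonnegative radial mollifier supported in $B(0,1/(2k))$, we obtain $0\leq\theta\leq1$ such that $\theta(r)=1$ for $|r|\leq1$, $\theta(r)=0$ for $|r|\geq2$, and $|\partial^\gamma\theta|\leq(Ck)^{|\gamma|}$ for $|\gamma|\leq k$. Put $\varphi(r)=\theta(r)-\theta(2r)$ and
\[
\chi_m(x)=\prod_\nu\varphi(2^{-m_\nu}r_\nu(x)).
\]
This function is supported in $\Omega_m$. Summing over $\max|m_\nu|\leq\Lambda$ gives
\[
\chi:=\sum_m\chi_m=\prod_\nu\big(\theta(2^{-\Lambda}r_\nu)-\theta(2^{\Lambda+1}r_\nu)\big).
\]
Thus $0\leq\chi\leq1$ and $|\nabla\chi|\leq Ckw$, where $w=1+\sum|r_\nu|^{-1}$. Moreover $\chi=1$ outside the set $F$ where some $|r_\nu|\leq2^{-\Lambda}$ or some $|r_\nu|\geq2^\Lambda$. By \eqref{defA}, \eqref{norms} and H\"older's inequality,
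\begin{equation}\label{cut}
\|(1-\chi)f\|_{H^1}\leq Ck\|we^{-c|x|/2}\|_{L^{5/2}}\|e^{-c|x|/2}\|_{L^{10}(F)}\leq Ck2^{-3\Lambda/10}.
\end{equation}

Consider now an admissible $m$ with $\max|m_\nu|\leq\Lambda$. Let $c_m$ be the minimum point of $Q_m$, and let $B_m$ be the positive matrix with $|B_my|^2=\sum4^{-m_\nu}|\ell_\nu y|^2$. In the coordinates $z=B_m(x-c_m)$ we have
\[
Q_m(x)=Q_m(c_m)+|z|^2,\qquad\|B_m^{-1}\|\leq2^\Lambda,\qquad\|B_m\|\leq C2^\Lambda.
\]
On $\Omega_m$ we have $Q_m\leq4\#\cI$, hence $|z|\leq L$. If $|B_my|=1$, then $|\ell_\nu y|\leq2^{m_\nu}$ for all $\nu$, so that $|y|_x\leq2$ on $\Omega_m$. By \eqref{polar},
\[
|\partial_z^\gamma f|\leq C(2eAk)^{|\gamma|}\quad\text{on }\Omega_m,\qquad|\gamma|\leq k.
\]
Each $2^{-m_\nu}r_\nu$ is an affine function of $z$ whose linear part has norm at most $1$, so $|\partial_z^\gamma\chi_m|\leq C(Ck)^{|\gamma|}$ as well. We conclude that
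\[
|\partial_z^\gamma(\chi_mf)|\leq C(A_1k)^{|\gamma|},\qquad|\gamma|\leq k,
\]
with $C$ and $A_1\geq1$ independent of $m$ and $k$.

Choose $k=\lfloor s/A_1\rfloor$. Then $k$ and $\Lambda$ are comparable to $n$ for large $n$, and $\Lambda\leq n/2$. Lemma \ref{hermite}, applied in the variable $z$, yields $g_m=\tilde P_me^{-sQ_m}$ with $\deg\tilde P_m\leq n$. Since $sQ_m=Q_{(m_\nu-\sigma)}$, we have $g_m\in\cV_n$. Returning to the variable $x$ costs at most a factor $C2^{(d/2+1)\Lambda}\leq C2^{k/2}$ in the $H^1$ norm, so
\[
\|\chi_mf-g_m\|_{H^1}\leq Cn2^{-k/2}.
\]
Together with \eqref{cut} and Lemma \ref{count}, this gives the desired estimate for $f_n=\sum g_m$.

It remains to bound the coefficients. As $g_m$ is an orthogonal projection of $\chi_mf$, we have $\|g_m\|_{L^2}\leq C$. Take $x^*\in\Omega_m$, so that $|x^*|\leq C2^n$. On the ball $B(x^*,2^{-n})$ we have $Q_m\leq C$, hence the $L^2$ norm of $\tilde P_m$ on this ball is at most $e^{Cn}$. The coefficients of a polynomial of degree $n$ are bounded by $C^n$ times its $L^2$ norm on the unit ball. Rescaling and translating give the bound $2^{Cn^2}$.
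\end{proof}

\section{Proof of the main result (Theorem \ref{main})}\label{proof}
By elliptic regularity, $\psi$ is real analytic outside $\Sigma$. We first derive the equations satisfied by its distortions, and then treat the two assertions of the theorem separately.

\subsection{The distorted equation}
Let $v\in\cL$. For real $|\lambda|\leq1/4$ the map $\Phi_\lambda(x)=x+\lambda X(x)$ is a bi-Lipschitz homeomorphism of $\rd$. Set
\[
u(\lambda)=\psi\circ\Phi_\lambda,\qquad M_\lambda=(I+\lambda DX)^{-1},\qquad J_\lambda=\det(I+\lambda DX),
\]
\[
V_\lambda=\sum_\nu q_\nu\big((r_\nu+\lambda\ell_\nu X)\cdot(r_\nu+\lambda\ell_\nu X)\big)^{-1/2}.
\]
We have $(\nabla\psi)\circ\Phi_\lambda=M_\lambda^T\nabla u(\lambda)$. Changing variables in the weak form of \eqref{eq}, and differentiating $u$ with respect to $\lambda$, we find
\begin{gather}
-\dv(J_\lambda M_\lambda M_\lambda^T\nabla u)+J_\lambda(V_\lambda-E)u=0,\label{dist}\\
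\partial_\lambda u=(M_\lambda X)\cdot\nabla u.\label{transport}
\end{gather}
The coefficients are holomorphic in the complex disc $|\lambda|\leq1/4$. Indeed, by \eqref{X} the expression under the square root equals $|r_\nu|^2(1+\zeta)$ with $|\zeta|\leq9/16$. In this disc, uniformly in $v\in\cL$,
\begin{equation}\label{coef}
|J_\lambda-1|+|J_\lambda M_\lambda M_\lambda^T-I|\leq C|\lambda|,\qquad|V_\lambda|\leq C\sum_\nu|r_\nu|^{-1}.
\end{equation}
The derivative lost in \eqref{transport} will be recovered from \eqref{dist}.

\subsection{Proof of Theorem \ref{main}: the decay in a narrow sector}
Assume \eqref{decay}. By Proposition \ref{ext} it is enough to show that $\psi\in\cA$. Fix $p=d+1$ and, by Lemma \ref{boot}, $\kappa_0\in(0,\kappa_p/3]$ such that $\psi\in W^{1,p}_{3\kappa_0}$. In this subsection all constants are independent of $v\in\cL$.

\begin{proposition}\label{ode}
There exist $\lambda_0,C_0>0$ and operators $T(\lambda)$, $G(\lambda)$, holomorphic for $|\lambda|\leq\lambda_0$, such that
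\begin{equation}\label{TG}
\|T(\lambda)\|_{L^p_\kappa\to W^{1,p}_\kappa}\leq C_0,\qquad\|G(\lambda)\|_{L^p_{\kappa'}\to L^p_\kappa}\leq\frac{C_0}{\kappa'-\kappa}
\end{equation}
for $0\leq\kappa<\kappa'\leq\kappa_0$. For $\kappa<\kappa_0$ the map $\lambda\mapsto u(\lambda)$ is smooth from $(-\lambda_0,\lambda_0)$ to $W^{1,p}_\kappa$, and
\begin{equation}\label{system}
u=T(\lambda)u,\qquad\partial_\lambda u=G(\lambda)u.
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{res}, \eqref{coef} and a Neumann series, the operator
\[
L_\lambda=1-\dv(J_\lambda M_\lambda M_\lambda^T\nabla):W^{1,p}_\kappa\to W^{-1,p}_\kappa
\]
has a uniformly bounded holomorphic inverse for $|\lambda|\leq\lambda_0$ and $0\leq\kappa\leq\kappa_0$, if $\lambda_0$ is small. Define
\[
T(\lambda)=L_\lambda^{-1}\big(1+J_\lambda(E-V_\lambda)\big),\qquad G(\lambda)=(M_\lambda X)\cdot\nabla T(\lambda).
\]
The bounds \eqref{TG} follow from \eqref{hardy}, \eqref{coef}, \eqref{X} and \eqref{loss}.

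Decreasing $\lambda_0$, we may assume $\langle\Phi_\lambda(x)\rangle\geq\px/2$ for real $\lambda$. Then $u(\lambda)\in W^{1,p}_{\kappa_0}$, and \eqref{dist} says that $u=T(\lambda)u$. Moreover the maps $\phi\mapsto\phi\circ\Phi_\lambda$ and $\phi\mapsto X\cdot(\nabla\phi)\circ\Phi_\lambda$ are uniformly bounded from $W^{1,p}_{3\kappa_0}$ to $L^p_{\kappa_0}$. Approximating $\psi$ by test functions, we see that $u$ is of class $C^1$ with values in $L^p_{\kappa_0}$ and satisfies \eqref{transport}. This proves \eqref{system}.

If $u$ is of class $C^k$ in $L^p_\kappa$ for all $\kappa<\kappa_0$, the second equation shows that it is of class $C^{k+1}$ in the same spaces. The first equation then gives the smoothness in $W^{1,p}_\kappa$.
\end{proof}

Let $u_k=\partial_\lambda^ku(0)/k!$. Since $p>d$, evaluation at a point is continuous on $W^{1,p}_\kappa$. Hence, for $x\notin\Sigma$,
\begin{equation}\label{uk}
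u_k(x)=\frac1{k!}(y\cdot\nabla)^k\psi(x),\qquad\text{where }y=X(x).
\end{equation}
Following the scheme of \cite{CN}, we estimate the partial sums
\[
S_n^\tau=\sum_{k\leq n}\tau^ka_k,\qquad a_k=\sup_{0\leq\kappa<\kappa_0}(\kappa_0-\kappa)^k\|u_k\|_{L^p_\kappa}.
\]
The factor $(\kappa_0-\kappa)^k$ compensates the growth of $X$ at infinity, as in Ovsyannikov's theorem \cite{Ov}.

\begin{proposition}\label{sums}
If $\tau>0$ is small enough, then $S_n^\tau\leq2\|\psi\|_{L^p_{\kappa_0}}$ for all $n$ and all $v\in\cL$.
\end{proposition}
\begin{proof}
Write $G(\lambda)=\sum\lambda^jG_j$. By Cauchy's inequalities, $G_j$ satisfies the second bound in \eqref{TG} with an extra factor $\lambda_0^{-j}$. From \eqref{system},
\[
(k+1)u_{k+1}=\sum_{j\leq k}G_ju_{k-j}.
\]
Given $\kappa<\kappa_0$, put $\delta=\kappa_0-\kappa\leq1$ and $\kappa'=\kappa+\delta/(k+2)$. Then $\kappa_0-\kappa'=\delta(k+1)/(k+2)$, and so $\|u_{k-j}\|_{L^p_{\kappa'}}\leq e\delta^{j-k}a_{k-j}$. It follows that
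\[
\delta^{k+1}\|u_{k+1}\|_{L^p_\kappa}\leq eC_0\frac{k+2}{k+1}\sum_{j\leq k}\lambda_0^{-j}\delta^ja_{k-j}\leq2eC_0\sum_{j\leq k}\lambda_0^{-j}a_{k-j}.
\]
In particular all $a_k$ are finite. For $\tau\leq\lambda_0/2$ we obtain
\[
S_n^\tau\leq a_0+4eC_0\tau S_{n-1}^\tau,\qquad a_0\leq\|\psi\|_{L^p_{\kappa_0}}.
\]
The claim follows by induction if also $8eC_0\tau\leq1$.
\end{proof}

We can now conclude. With $A=2/(\tau\kappa_0)\geq2/\lambda_0$, Proposition \ref{sums} gives $\|u_k\|_{L^p_{\kappa_0/2}}\leq CA^k$. Writing $T(\lambda)=\sum\lambda^jT_j$, we have $u_k=\sum_{j\leq k}T_ju_{k-j}$, so the same bound holds in $W^{1,p}_{\kappa_0/2}$ with a larger $C$. By the Sobolev embedding,
\[
|u_k(x)|\leq CA^ke^{-\kappa_0|x|/2},\qquad x\in\rd,\ k\geq0,\ v\in\cL.
\]
Given $x\notin\Sigma$ and $y$ with $|y|_x=1$, we choose $v$ by Lemma \ref{kirs} and use \eqref{uk}. This is \eqref{defA}, and \eqref{bound} is proved.\qed

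\subsection{Proof of Theorem \ref{main}: the full sector}
We now assume only $\psi\in H^1(\rd)$. Fix $x^0+iy\in\cC_1$. By Lemma \ref{kirs} there exists $v\in\cL\cap C_0^\infty$, with Lipschitz constant $\vartheta<1$, such that $X=y$ on a ball $\omega\subset\rd\setminus\Sigma$ centred at $x^0$. Constants may now depend on $v$.

We first check that \eqref{dist} remains elliptic for $\lambda=i\mu$, $0\leq\mu\leq1$. Given $\eta\in\rd$, write $M_\lambda^T\eta=\eta'+i\eta''$. From $(I+i\mu DX^T)(\eta'+i\eta'')=\eta$ we get $\eta''=-\mu DX^T\eta'$, hence $|\eta''|\leq\vartheta|\eta'|$ and $|\eta|\leq2|\eta'|$. Therefore
\[
\re(M_\lambda M_\lambda^T\eta\cdot\eta)=|\eta'|^2-|\eta''|^2\geq(1-\vartheta^2)|\eta|^2/4.
\]
Similarly,
\[
\re\big((r_\nu+\lambda\ell_\nu X)\cdot(r_\nu+\lambda\ell_\nu X)\big)\geq(1-\vartheta^2)|r_\nu|^2.
\]
Both inequalities persist, with smaller constants, for $\lambda$ in a convex neighbourhood $\mathcal O$ of the segment $[0,i]$, in which $M_\lambda$ and $J_\lambda^{-1}$ are bounded and holomorphic.

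Let $\Delta_\lambda=J_\lambda^{-1}\dv(J_\lambda M_\lambda M_\lambda^T\nabla)$. It differs from $\dv(M_\lambda M_\lambda^T\nabla)$ by a first order operator with bounded coefficients, and $M_\lambda M_\lambda^T$ is a symmetric matrix with uniformly positive real part. By the Lax--Milgram lemma, $\varrho-\Delta_\lambda:H^1\to H^{-1}$ is invertible for all $\lambda\in\mathcal O$ if the constant $\varrho$ is large. By \eqref{hardy},
\[
\tilde T(\lambda)=(\varrho-\Delta_\lambda)^{-1}(\varrho+E-V_\lambda):L^2\to H^1
\]
is bounded and holomorphic. Since $X$ is now bounded, $\tilde G(\lambda)=(M_\lambda X)\cdot\nabla\tilde T(\lambda)$ is a holomorphic family of bounded operators on $L^2$.

For small real $\lambda$, \eqref{dist} and \eqref{transport} give $u=\tilde T(\lambda)u$ and $\partial_\lambda u=\tilde G(\lambda)u$ in $L^2$, as before. The latter is a linear ordinary differential equation in a Banach space, so its solution extends holomorphically to $\mathcal O$. The former identity extends with it. On $\omega$ the two equations become
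\[
\Delta u(\lambda)=(V(x+\lambda y)-E)u(\lambda),\qquad\partial_\lambda u=y\cdot\nabla u.
\]
After shrinking $\omega$ and $\mathcal O$, the function $V(x+\lambda y)$ is holomorphic and bounded for $x$ in a complex neighbourhood of $\bar\omega$ and $\lambda\in\mathcal O$. The interior analytic estimates for elliptic equations \cite{MN} then give
\[
|\partial^\alpha u(\lambda)(x^0)|\leq C^{|\alpha|+1}\alpha!\,\|u(\lambda)\|_{L^2(\omega)},
\]
with $C$ independent of $\lambda$. Hence
\[
U(\lambda,w)=\sum_\alpha\frac{\partial^\alpha u(\lambda)(x^0)}{\alpha!}w^\alpha
\]
is holomorphic for $\lambda\in\mathcal O$ and $|w|<\delta$, for some $\delta>0$. It satisfies $U(0,w)=\psi(x^0+w)$ and $\partial_\lambda U=y\cdot\partial_wU$. Thus the germs $U(i\mu,\cdot)$, placed at the points $x^0+i\mu y$, form an analytic continuation of $\psi$ along the segment from $x^0$ to $x^0+iy$.

Define $F(x^0+iy)$ as the final value of the continuation along this segment. If $x'+iy'$ is close to $x^0+iy$, the same germs continue $\psi$ along the segment from $x'$ to $x'+iy'$, so that
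\[
F(x'+iy')=U(i,\,x'+iy'-x^0-iy).
\]
Hence $F$ is holomorphic in $\cC_1$, and it extends $\psi$.\qed

\section{Remarks and applications}\label{appl}
\subsection{Explicitly correlated Gaussians}
We remove the polynomial prefactors in Theorem \ref{approx} by finite differences.

\begin{proof}[Proof of Theorem \ref{gauss}]
We know that $\psi\in\cA$. Let $\sum P_me^{-Q_m}$ be its approximation in $\cV_n$. Each $P_me^{-Q_m}$ is a linear combination of the derivatives $\partial^\alpha e^{-Q_m}$, $|\alpha|\leq n$. These are the limits in $H^1$, as $h\to0$, of difference quotients involving only the translates $e^{-Q_m(x+h\alpha')}$ with $|\alpha'|\leq n$. There are $O(n^{3N})$ such translates, and each is a multiple of a function \eqref{ecg}. For small $h$ we thus obtain an error $Ce^{-cn}$ with $O(n^{4N})$ terms, which is the first assertion.

In the invariant case the $Q_m$ are invariant, so averaging the $P_m$ over $O(3)$ does not increase the error. An $O(3)$-invariant polynomial is a polynomial in the products $x_i\cdot x_j$ \cite[Chapter II]{Weyl}, hence in the $N(N+1)/2$ quantities $|r_\nu|^2$, and we can take it of degree at most $n/2$ in them. Then $P_me^{-Q_m}$ is a combination of derivatives of $\exp(-\sum t_\nu|r_\nu|^2)$ with respect to the $t_\nu$, at $t_\nu=4^{-m_\nu}$. Forward difference quotients in the $t_\nu$ use $O(n^{N(N+1)/2})$ functions \eqref{ecg} with $\xi=0$. The total number of terms is $O(n^{N(N+3)/2})$.
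\end{proof}

\subsection{Energy levels}
Let $\mathfrak h[u]=\int(|\nabla u|^2+V|u|^2)\,dx$, which is a bounded form on $H^1(\rd)$.

\begin{proof}[Proof of Theorem \ref{energy}]
Take real orthonormal eigenfunctions $\psi_1,\ldots,\psi_j$ for $E_1,\ldots,E_j$, and their approximations $\psi_{i,n}\in\cV_n$ from Theorem \ref{approx}. Fix an integer $\mu_0>|E_j|+1$. The projection $\cS$ is orthogonal also in $H^1$. Hence, for $t\in\R^j$ with $|t|=1$ and $u_t=\sum t_i\cS\psi_{i,n}$,
\begin{equation}\label{trial}
\mathfrak h[u_t]-\mu\|u_t\|_{L^2}^2\leq E_j-\mu+C_2e^{-cn},\qquad|\mu|\leq\mu_0.
\end{equation}
The estimate for $E_j^{(n)}$ follows from the min-max principle.

For the algorithm we use all the functions $\cS(x^\alpha e^{-Q_m})$ with $|\alpha|\leq n$ and $m\in\Z^\cI\cap[-n,n]^\cI$. Their number is polynomial in $n$. Let $\mathbf H$ and $\mathbf S$ be the matrices of $\mathfrak h$ and of the $L^2$ product in this family, and put $\delta_n=2^{-n^3}$. We show below that rational symmetric matrices with
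\[
\|\tilde{\mathbf H}-\mathbf H\|+\mu_0\|\tilde{\mathbf S}-\mathbf S\|\leq\delta_n
\]
can be computed in time polynomial in $n$. For rational $|\mu|\leq\mu_0$, we test whether $\tilde{\mathbf H}-\mu\tilde{\mathbf S}+\delta_nI$ has at least $j$ negative eigenvalues. This is done exactly, in polynomial time, by applying Descartes' rule of signs to the characteristic polynomial.

If the test succeeds, $\mathbf H-\mu\mathbf S$ is negative definite on a space of dimension $j$, so $\mu>E_j$ by the min-max principle. Conversely, $u_t$ has a coefficient vector that is linear in $t$ and has length at most $2^{Cn^2}$, and $2\delta_n2^{2Cn^2}<C_2e^{-cn}$ for large $n$. By \eqref{trial}, the test succeeds whenever $\mu\geq E_j+2C_2e^{-cn}$. Bisection in $[-\mu_0,\mu_0]$, with $n$ a sufficiently large fixed multiple of $b$, therefore gives $E_j$ within $2^{-b}$.

It remains to compute the entries. They are sums of a bounded number of integrals
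\[
\int Pe^{-Q}\,dx,\qquad\int Pe^{-Q}|r_\nu|^{-1}\,dx,
\]
where $P$ has degree $O(n)$, $Q=\sum t_{\nu'}|r_{\nu'}|^2$ with $t_{\nu'}>0$, and all coefficients are rational with $O(n)$ bits. A rational affine change of variables with Jacobian $\pm1$ brings $Q$ to the form
\[
\alpha_0+\alpha_1|r_\nu-\xi|^2+\sum_{i\geq2}\alpha_i|w_i|^2,\qquad\alpha_0\geq0,\quad\alpha_i>0\ \ (i\geq1).
\]
The number of variables is fixed, so $P$ can be rewritten in the new variables in polynomial time. The integrals then reduce to Gaussian moments and to derivatives in $\xi$, of order $O(n)$, of the classical formula
\[
\int_{\R^3}\frac{e^{-\alpha_1|r-\xi|^2}}{|r|}\,dr=\frac{2\pi}{\alpha_1}F_0(\alpha_1|\xi|^2),\qquad F_l(t)=\int_0^1s^{2l}e^{-ts^2}\,ds,
\]
where $F_l'=-F_{l+1}$. So each entry is a sum of polynomially many products of rational numbers of polynomial length, their square roots, powers of $\sqrt\pi$, and values $e^{-\alpha_0}$ and $F_l(t)$. All of these can be computed to $b'$ bits in time polynomial in $n+b'$. For $F_l(t)$ one uses the Taylor series if $t\leq b'+l+1$, and otherwise extends the integral to $(0,\infty)$, with an error at most $e^{-t}$.
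\end{proof}

\subsection{Sharpness of the results}\label{sharp}
We first show that no nonzero solution $\psi\in H^1(\rd)$ of \eqref{eq} extends holomorphically to $\cC_\eps$ with $\eps>1$. Consider the point $z^0$ with $z_1^0=R_1+\delta(1,i,0)$ and with the other electrons at distinct real positions away from the nuclei. For small $\delta$ it lies on the boundary of $\cC_1$. The function $\rho=(z_1-R_1)\cdot(z_1-R_1)$ vanishes at $z^0$ with nonzero differential, while all the other terms of $V$ are holomorphic near $z^0$. If $\psi$ were holomorphic in $\cC_\eps$, the equation would give $Z_1^2\psi^2=\rho h^2$ near $z^0$, with $h$ holomorphic. Along $\rho=0$ the left-hand side vanishes to even order and the right-hand side to odd order, unless $\psi=0$ identically.

Next we consider the exponent. Let $0<\eps\leq1/2$, and let $\mathcal B$ be the set of holomorphic functions in $\cC_\eps$ with $|f(x+iy)|\leq e^{-|x|}$. By Proposition \ref{ext} and Theorem \ref{approx}, the spaces $\cV_n$ approximate all of $\mathcal B$ with error $C\exp(-c(\dim\cV_n)^{1/(4N)})$. No other sequence of spaces gives a larger exponent.

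\begin{proposition}
There exists $C>0$ such that, for every $D\geq1$ and every subspace $W\subset L^2(\rd)$ of dimension at most $D$, some $f\in\mathcal B$ has distance at least $\exp(-CD^{1/(4N)})$ from $W$.
\end{proposition}
\begin{proof}
We may assume $R_1=0$, since a translation changes the bound defining $\mathcal B$ only by a constant factor. For $z\in\C^3$ with $|\im z|<|\re z|/2$, put $\rho=(z\cdot z)^{1/2}$. Then $|\arg\rho|\leq\pi/4$, $|z|\leq C|\rho|$ and $\re\rho^2\geq\frac34|\re z|^2$. Consider the functions
\[
g_{j,Y}(z)=\rho^{ij/n}\,Y(z/\rho)\,e^{-\rho^2},\qquad j\in\Z,\quad|j|\leq n^2,
\]
where $Y$ runs over an orthonormal basis of spherical harmonics of degree at most $n$, written as homogeneous polynomials. There are more than $n^4$ of them, and $|g_{j,Y}(z)|\leq C^ne^{-\frac34|\re z|^2}$. On the real shell $e^{-2\pi n}<|x|<1$ they are orthogonal, with squared norm $2\pi n$, for the measure $e^{2|x|^2}|x|^{-3}dx$, whose density there is at most $e^{Cn}$.

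Let $F$ be the span of the products $g_{j_1,Y_1}(z_1)\cdots g_{j_N,Y_N}(z_N)$. Then $\dim F>n^{4N}$, and the coefficients of any $f\in F$ are bounded by $e^{Cn}\|f\|_{L^2}$. Hence every $f\in F$ with $\|f\|_{L^2}=e^{-C'n}$ belongs to $\mathcal B$, if $C'$ is large. For $n=\lceil D^{1/(4N)}\rceil$, one such $f$ is orthogonal to $W$.
\end{proof}

\end{document}
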